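\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kb}{\overline{k}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Car}{\mathsf C}
\newcommand{\DD}{\mathcal D}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
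\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{question}{Question}

\title[Amitsur's problem for tori]{Amitsur's problem for torsors under algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amitsur's conjecture on Severi--Brauer varieties predicts that, for certain tori $T$, two torsors which generate the same subgroup of $H^1(k,T)$ are birational. We prove that this fails for general tori, in the strongest possible way. Over every number field, and over $\CC(x,y)$, we construct for each $n\ge 3$ a torsor $X$ of order $n$ whose multiples $X^{(r)}$, with $r$ prime to $n$, are all stably birational, while $X^{(r)}$ and $X^{(s)}$ are birational only if $r\equiv\pm s \pmod n$. Over a number field, these varieties are moreover isomorphic over every completion.
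\end{abstract}

\maketitle

\section{Introduction}

\subsection{Amitsur's conjecture}
Let $A$ be a central simple algebra over a field $k$, and let $\SB(A)$ be its Severi--Brauer variety. Amitsur \cite{Ami55} showed that the birational class of $\SB(A)$ determines the subgroup of $\Br(k)$ generated by $A$. He conjectured the converse: two algebras of the same degree which generate the same subgroup should have birational Severi--Brauer varieties. These varieties are always stably birational, so the conjecture is a cancellation problem.

Amitsur proved it for cyclic algebras, and Roquette \cite{Roq64} for solvable crossed products. Further cases are due to Tregub \cite{Tre91} and Krashen \cite{Kra08}. More recently, Koll\'ar reduced the conjecture to prime power degrees.

\begin{thm}[{\cite[Theorem 1]{Kol25}}]
Let $A$ and $A'$ be central simple $k$-algebras of the same degree, and assume that this degree has at least two distinct prime factors. Then $\SB(A)$ and $\SB(A')$ are birational if and only if $A$ and $A'$ generate the same subgroup of $\Br(k)$.
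\end{thm}

The conjecture has been extended to generalised Severi--Brauer varieties \cite{Kra08} and to products of Severi--Brauer varieties \cite{Kol25}; see \cite{Kol05,Hog09} for products of conics and of surfaces. In this paper we study its extension to torsors under tori.

\subsection{Are the multiples of a torsor birational?}
Let $T$ be a $k$-torus and $X$ a $T$-torsor. The \emph{order} of $X$ is the order of its class $[X]\in H^1(k,T)$. For $r\in\ZZ$ we write $X^{(r)}$ for the torsor of class $r[X]$. If $r$ is prime to the order, then $X$ and $X^{(r)}$ have points over exactly the same extensions of $k$.

\begin{question}
Let $X$ be a torsor of order $n$ under a torus, and let $r$ be prime to $n$. Is $X^{(r)}$ birational to $X$? Is this true at least when the two are stably birational?
\end{question}

Amitsur's conjecture is a special case. Indeed, if $K\subset A$ is an \'etale subalgebra of degree $\deg A$, then $\SB(A)$ has a dense open subset $X$ which is a torsor under $T=R_{K/k}\Gm/\Gm$. The group $H^1(k,T)$ is the kernel of $\Br(k)\to\Br(K)$, and $X^{(r)}$ is open in the Severi--Brauer variety of the same dimension and of class $r[A]$.

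For every torus, the inversion of $T$ gives an isomorphism of varieties $X^{(r)}\simeq X^{(-r)}$. Hence the answer is positive for $n\in\{1,2,3,4,6\}$, and for any $n\ge3$ the generators of $\langle[X]\rangle$ fall into at most $\varphi(n)/2$ birational classes, where $\varphi$ is Euler's function. We know neither a printed formulation of the question for arbitrary tori, nor an earlier example with more than one birational class.

\subsection{The main result}
We show that the upper bound $\varphi(n)/2$ is attained for every $n\geq 3$.

\begin{maintheorem}\label{thm:main}
Let $k$ be a number field, or let $k=k_0(t)$ with $k_0$ a Hilbertian field of characteristic zero. For each $n\ge 3$ there exist a $k$-torus $T$ and a $T$-torsor $X$ of order $n$ such that the following hold for all integers $r,s$ prime to $n$:
\begin{enumerate}
\item\label{main1} $X^{(r)}$ and $X^{(s)}$ are birational over $k$ if and only if $r\equiv\pm s\pmod n$;
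\item\label{main2} $X^{(r)}$ and $X^{(s)}$ are stably birational over $k$;
\item\label{main3} if $k$ is a number field, the varieties $X^{(r)}$ and $X^{(s)}$ are isomorphic over every completion of $k$.
\end{enumerate}
\end{maintheorem}

Both parts of the question thus have a negative answer, already for $k=\QQ$, $n=5$ and $r=2$. As $\CC(x)$ is Hilbertian, the theorem also applies to $k=\CC(x,y)$.

\subsection{The strategy of the proof and a rigidity statement}
Let $T$ be a non-trivial torus, with character lattice $M$ and cocharacter lattice $N$, and let $G$ be a finite group through which the Galois group acts on them. We measure the complexity of $T$ by the number
\[
\beta(T)=\min_{0\ne m\in M,\ 0\neq v\in N}\ \frac1{|G|}\sum_{g\in G}|\langle gm,v\rangle|.
\]
When it is large, the birational classification of $T$-torsors reduces to the biregular one.

\begin{maintheorem}\label{thm:rigid}
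Let $T$ and $T'$ be non-trivial tori over a field of characteristic zero, with $\beta(T)>8$ and $\beta(T')>8$. Then every birational map from a $T$-torsor to a $T'$-torsor is an isomorphism.
\end{maintheorem}

We prove this in Section~\ref{sec:rigid} by the Noether--Fano method \cite{IM71,Cor95}, which we phrase in terms of valuations. For the equivariant version of this method on toric threefolds, see \cite{CDK23}. The main estimate bounds the singularities of a Laurent polynomial in terms of the lattice points in a dilate of the difference body of its Newton polytope. It is obtained by reduction to positive characteristic. The use of Frobenius to bound discrepancies is due to Hara and Watanabe \cite{HW02}, and the relation between toric Frobenius splittings and lattice points is studied in \cite{Pay09}.

In Section~\ref{sec:examples} we construct tori with large $\beta$ from ideals of cyclotomic fields. Such ideals have been used in rationality problems since the work of Swan and Voskresenski\u{\i} \cite{Swa69,Vos98}, as a source of stable birational invariants. No stable invariant can distinguish our torsors. We use instead that there are too many ideal classes for all of them to have small $\beta$. The automorphisms of the resulting torus are the units of $\ZZ[\zeta_p]$, and Theorem~\ref{thm:main} comes down to a congruence satisfied by these units.

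\begin{rem}
Theorem~\ref{thm:main} does not decide Amitsur's original conjecture, since Theorem~\ref{thm:rigid} does not apply to the tori $R_{K/k}\Gm/\Gm$ (Example~\ref{ex:SB}). It shows that a proof of the conjecture has to use special properties of these tori. Our examples come from a counting argument and have very large dimension. We do not know the smallest dimension in which the question has a negative answer.
\end{rem}

\section{Preliminaries on torsors under tori}

\subsection{Notation and conventions}
The following notation is used in the whole paper.
\begin{itemize}
\item The field $k$ has characteristic zero, $\kb$ is an algebraic closure, and $\Xb=X\times_k\kb$. Maps between $k$-varieties are defined over $k$.
\item $T$ is a $k$-torus of dimension $d\ge1$, and $M$, $N$, $G$ are as in the introduction.
\item For a $T$-torsor $X$, we fix a point of $X(\kb)$. It identifies $\kb[X]$ with the ring of Laurent polynomials $\bigoplus_{m\in M}\kb\chi^m$. This ring is factorial, and its units are the non-zero multiples of the $\chi^m$. For $\sigma\in\Gal(\kb/k)$ we have $\sigma(\chi^m)\in\kb^\times\chi^{\sigma m}$.
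\item The \emph{Newton polytope} of a non-zero Laurent polynomial is the convex hull of its exponents in $M_\RR=M\otimes\RR$.
\end{itemize}

\begin{lem}\label{lem:iso}
Two $T$-torsors $X$ and $X'$ are isomorphic as $k$-varieties if and only if $u_*[X]=[X']$ for some automorphism $u$ of the $k$-group $T$.
\end{lem}

\begin{proof}
An isomorphism $\psi\colon X\to X'$ preserves the units of the coordinate rings. Over $\kb$ it therefore satisfies $\psi(tx)=u(t)\psi(x)$ for a unique group automorphism $u$. By uniqueness, $u$ is defined over $k$, and then $u_*[X]=[X']$. Conversely, this equality means that there is a $u$-equivariant isomorphism $X\to X'$.
\end{proof}

\subsection{Divisors over a torsor}
A \emph{divisor over $\Xb$} is a prime divisor $E$ on a smooth birational model of $\Xb$. We identify it with its valuation $\ord_E$ on $\kb(X)$. Choose a basis $m_1,\dots,m_d$ of $M$ and put
\[
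\omega=\dlog\chi^{m_1}\wedge\dots\wedge\dlog\chi^{m_d}.
\]
We attach to $E$ an integer $a(E)$ and a vector $v_E\in N$, given by
\[
a(E)=1+\ord_E(\omega),\qquad \langle m,v_E\rangle=\ord_E(\chi^m).
\]
Each primitive vector $v\in N$ defines a \emph{toric divisor} $E_v$. The order along $E_v$ of a Laurent polynomial is the minimum of $\langle\,\cdot\,,v\rangle$ on its Newton polytope.

\begin{lem}\label{lem:discrepancy}
Let $E$ be a divisor over $\Xb$.
\begin{enumerate}
\item We have $a(E)\ge0$, with equality if and only if $E$ is toric.
\item If $v_E=0$, then either $E$ is a prime divisor of $\Xb$, or $a(E)\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be a smooth toric compactification of $\Xb$, with boundary $D$. The divisor of $\omega$ on $Y$ is $-D$, so $a(E)$ is the log discrepancy of $E$ for the simple normal crossing pair $(Y,D)$. Such a pair is log canonical, and its divisors of log discrepancy zero are those obtained by repeatedly blowing up strata (see \cite[\S2.3]{KM98}). These are the toric ones. If $v_E=0$, then $\ord_E$ is non-negative on $\kb[X]$, so $E$ has a centre on $\Xb$. The second claim follows because smooth varieties are terminal.
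\end{proof}

\subsection{The invariant $\beta$}

\begin{mydef}
Let $G$ be a finite group, $M\neq0$ a $G$-lattice and $N$ its dual. For $v\in N$ we define a seminorm on $M_\RR$ by
\[
\|m\|_v=\frac1{|G|}\sum_{g\in G}|\langle gm,v\rangle|.
\]
We denote by $\beta(M)$ the minimum of $\|m\|_v$ over all non-zero $m\in M$ and $v\in N$. For the character lattice of a torus $T$, this is $\beta(T)$.
\end{mydef}

\begin{ex}\label{ex:SB}
Let $K$ be an \'etale algebra of degree $n\ge2$. The character lattice of $R_{K/k}\Gm/\Gm$ is
\[
A_{n-1}=\{(x_1,\dots,x_n)\in\ZZ^n\mid x_1+\dots+x_n=0\},
\]
with $G$ permuting the coordinates. Pairing a root with a coordinate function shows that $\beta\le1$.
\end{ex}

\begin{lem}\label{lem:onesided}
Assume that $\beta(M)>1$. Let $m\in M_\RR$, $v\in N$ and $t\ge0$ be such that $\langle gm,v\rangle\ge-t$ for all $g\in G$. Then $\|m\|_v\le2t$.
\end{lem}

\begin{proof}
A primitive $G$-invariant element of $M$ would have seminorm $1$ for a suitable element of $N$. Hence $M^G=0$, and so $\sum_g gm=0$. The numbers $\langle gm,v\rangle$ thus add up to zero. The sum of their absolute values is then twice the sum of their negative parts, which gives at most $2t|G|$.
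\end{proof}

\section{Birational maps between torsors}\label{sec:rigid}

\subsection{Singularities of Laurent polynomials}
The first estimate does not involve the Galois action.

\begin{prop}\label{prop:lct}
Let $f\in\kb[X]$ be non-zero, with Newton polytope $P$. Let $c>0$ be such that $c(P-P)\cap M=\{0\}$. Then every divisor $E$ over $\Xb$ satisfies
\[
c\Bigl(\ord_E(f)-\min_{m\in P}\langle m,v_E\rangle\Bigr)\le a(E).
\]
\end{prop}

\begin{proof}
Shrinking a model around the generic point of $E$, we find a smooth variety $U$ with \'etale coordinates $x_1,\dots,x_d$ such that:
\begin{itemize}
\item $E=\{x_1=0\}$, and $U\setminus E$ is an open subset of $\Xb$;
\item each of the functions $f$, $\chi^{m_1},\dots,\chi^{m_d}$ and $\omega/(dx_1\wedge\dots\wedge dx_d)$ is a power of $x_1$ times a unit on $U$.
\end{itemize}
These data are defined over a finitely generated subring of $\kb$. For every large prime $\ell$ we can therefore specialise them to $\overline{\mathbb F}_\ell$, keeping the above properties, the irreducibility of $U$ and $E$, and the set of exponents of $f$. This changes none of $P$, $\ord_E(f)$, $v_E$ and $a(E)$. We now work over $\overline{\mathbb F}_\ell$.

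Let $\Car$ be the Cartier operator on rational $d$-forms (see \cite[\S1.3]{BK05}). If $y_1,\dots,y_d$ is a separating transcendence basis of the function field, every form has a unique expression
\[
\eta=\sum_{u\in\{0,\dots,\ell-1\}^d}h_u^\ell\,y^u\,\dlog y_1\wedge\dots\wedge\dlog y_d .
\]
Then $\Car(\eta)=h_0\dlog y_1\wedge\dots\wedge\dlog y_d$, and this form does not depend on the basis. We use two different bases.

First take $y_i=x_i$. Since $x_2,\dots,x_d$ restrict to a separating transcendence basis of the function field of $E$, the terms of lowest order along $E$ cannot cancel. Therefore
\begin{equation}\label{eq:cartier}
1+\ord_E(\eta)=\min_u\bigl(\ell\ord_E(h_u)+u_1\bigr)\le\ell\ord_E(h_0)=\ell\bigl(1+\ord_E\Car(\eta)\bigr).
\end{equation}

Next take $y_i=\chi^{m_i}$. We find $\Car(\omega)=\omega$, and $\Car(\chi^m\omega)=0$ for $m\notin\ell M$. Let $m_0$ be a vertex of $P$ at which $\langle\,\cdot\,,v_E\rangle$ is minimal, and put
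\[
j=\lfloor c\ell\rfloor,\qquad \eta=(\chi^{-m_0}f)^j\,\omega .
\]
As $m_0$ is a vertex, the constant term of $(\chi^{-m_0}f)^j$ is non-zero. All its exponents lie in $j(P-m_0)\subset\ell c(P-P)$, so by assumption $0$ is the only one in $\ell M$. Thus $\Car(\eta)$ is a non-zero constant multiple of $\omega$, and \eqref{eq:cartier} reads
\[
a(E)+\lfloor c\ell\rfloor\bigl(\ord_E(f)-\langle m_0,v_E\rangle\bigr)\le\ell\,a(E).
\]
We conclude by dividing by $\ell$ and letting $\ell$ tend to infinity.
\end{proof}

\subsection{Linear systems defined over the ground field}
In this subsection, $X$ is a $T$-torsor and $\beta=\beta(T)>8$. For a non-empty $G$-stable set $\Sigma\subset N$ of primitive vectors, we put
\[
\DD(X,\Sigma)=\{\text{prime divisors of }\Xb\}\cup\{E_v\mid v\in\Sigma\}.
\]
If $V$ is a non-zero finite-dimensional space of rational functions, $\ord_E(V)$ denotes the minimum of $\ord_E$ on $V\setminus\{0\}$.

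Let $H$ be the mobile linear system defined by such a space. The next statement provides an effective representative of $K+\frac1\mu H$ on all birational models at once, and describes its support.

\begin{prop}\label{prop:adjoint}
Let $V\subset k(X)$ be a $k$-subspace with $2\le\dim V<\infty$. There exist a rational number $\mu>0$, an integer $e>0$, a function $h\in\kb(X)^\times$ and a non-empty $G$-stable set $\Sigma\subset N$ of primitive vectors such that
\[
\lambda(E)=\ord_E(\omega)+\frac1e\ord_E(h)-\frac1\mu\ord_E(V)
\]
is non-negative for every divisor $E$ over $\Xb$, and is zero exactly when $E\in\DD(X,\Sigma)$.
\end{prop}

\begin{proof}
Choose $q\in\kb(X)^\times$ such that $W=q\,(V\otimes_k\kb)$ consists of Laurent polynomials without common factor. Let $P$ be the convex hull of the exponents of all elements of $W$. It is the Newton polytope of a general $f\in W$, and it is not a point since $\dim W\ge2$.

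The function $q$ is unique up to a unit of $\kb[X]$. As $V$ is defined over $k$, each Galois conjugate of $W$ is therefore the product of $W$ by a monomial. So $gP$ is a translate of $P$ for each $g\in G$. If $b\in M\otimes\QQ$ is the barycentre of the vertices of $P$, the polytope $P_0=P-b$ is $G$-invariant.

Define a $G$-invariant function on $N$ by
\[
w(v)=-\min_{m\in P_0}\langle m,v\rangle .
\]
It is non-negative, as $0\in P_0$. By Lemma~\ref{lem:onesided},
\begin{equation}\label{eq:norm}
\|m\|_v\le2w(v)\qquad\text{for all }m\in P_0,\ v\in N.
\end{equation}
Since $P_0$ contains a non-zero rational point and $\beta>0$, this shows that $w(v)>0$ for $v\ne0$. The values of $w$ are rational numbers with bounded denominators, so $w$ has a minimum $\mu>0$ on $N\setminus\{0\}$. Let $\Sigma$ be the set of vectors where it is attained. This set is $G$-stable, and its elements are primitive.

Take $v\in\Sigma$ and $0<c<\beta/(4\mu)$. By \eqref{eq:norm}, each $m\in c(P-P)=c(P_0-P_0)$ satisfies $\|m\|_v\le4c\mu<\beta$. Hence $c(P-P)\cap M=\{0\}$. We apply Proposition~\ref{prop:lct} to a general $f\in W$ and let $c$ tend to $\beta/(4\mu)$. For every $E$, this gives
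\begin{equation}\label{eq:ordW}
\ord_E(W)\le\ord_E(f)\le\langle b,v_E\rangle-w(v_E)+\frac{4\mu}{\beta}\,a(E).
\end{equation}

Choose $e>0$ such that $e/\mu\in\ZZ$ and $eb/\mu\in M$, and put $h=\chi^{eb/\mu}q^{-e/\mu}$. Then
\begin{equation}\label{eq:lambda}
\lambda(E)=a(E)-1+\frac{\langle b,v_E\rangle-\ord_E(W)}{\mu}
\ \ge\ \Bigl(1-\frac4\beta\Bigr)a(E)+\frac{w(v_E)}\mu-1,
\end{equation}
where the inequality is \eqref{eq:ordW}. Note that $1-4/\beta>1/2$. By Lemma~\ref{lem:discrepancy}, we are in one of the following four cases.
\begin{enumerate}
\item $E$ is a prime divisor of $\Xb$. Then $a(E)=1$, $v_E=0$ and $\ord_E(W)=0$, so $\lambda(E)=0$.
\item $v_E=0$ and $a(E)\ge2$. Then \eqref{eq:lambda} gives $\lambda(E)>0$.
\item $E=E_v$ is toric. Then $a(E)=0$ and $\ord_E(W)=\langle b,v\rangle-w(v)$. So $\lambda(E)=w(v)/\mu-1$ is non-negative, and it vanishes exactly for $v\in\Sigma$.
\item $v_E\ne0$ and $a(E)>0$. Then $w(v_E)\ge\mu$, and \eqref{eq:lambda} gives $\lambda(E)>0$.\qedhere
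\end{enumerate}
\end{proof}

We now show that the set of valuations $\DD(X,\Sigma)$ remembers the variety $\Xb$.

\begin{lem}\label{lem:recover}
Let $\Sigma\subset N$ be a non-empty $G$-stable set of primitive vectors, and write $\DD=\DD(X,\Sigma)$.
\begin{enumerate}
\item\label{rec1} A function in $\kb(X)$ having no pole along any element of $\DD$ is constant.
\item\label{rec2} An element $E\in\DD$ is a prime divisor of $\Xb$ if and only if there is a non-constant function with at most a simple pole along $E$ and no pole along the other elements of $\DD$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a function with no pole on $\Xb$ and at most simple poles along the $E_v$, $v\in\Sigma$. Then $f$ is a Laurent polynomial. Fix $v\in\Sigma$. As $\Sigma$ is $G$-stable, each exponent $m$ of $f$ satisfies $\langle gm,v\rangle\ge-1$ for all $g\in G$. Lemma~\ref{lem:onesided} gives $\|m\|_v\le2<\beta$, so $m=0$ and $f$ is constant. This proves \eqref{rec1} and the ``if'' part of \eqref{rec2}.

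Conversely, let $E\subset\Xb$ be defined by an irreducible Laurent polynomial $f$, and let $m$ be an exponent of $f$. The function $\chi^m/f$ has no pole along any toric divisor, and its only pole on $\Xb$ is a simple pole along $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $X$ be a $T$-torsor, $X'$ a $T'$-torsor and $\psi\colon X\dashrightarrow X'$ a birational map. We use $\psi$ to identify $k(X)$ with $k(X')$, and the divisors over $\Xb$ with those over $\overline{X'}$. Choose a non-constant $f\in k(X)$ and let $V=k\oplus kf$.

We apply Proposition~\ref{prop:adjoint} to $V$, once on $X$ and once on $X'$. We obtain numbers $\mu,\mu'$ and non-negative functions $\lambda,\lambda'$, whose zero sets are $\DD=\DD(X,\Sigma)$ and $\DD'=\DD(X',\Sigma')$. Exchanging the two torsors if necessary, we may assume that $\mu\le\mu'$. The quotient of the two forms $\omega'$ and $\omega$ is a rational function. Clearing denominators, we thus find an integer $l>0$ and a function $h_0\in\kb(X)^\times$ such that
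\[
l\bigl(\lambda'(E)-\lambda(E)\bigr)=\ord_E(h_0)+j\ord_E(V)\qquad\text{for all }E,
\]
where $j=l(1/\mu-1/\mu')$ is a non-negative integer.

For $E\in\DD$, the left-hand side is non-negative. Hence neither $h_0$ nor $h_0f^j$ has a pole along an element of $\DD$, and both are constant by Lemma~\ref{lem:recover}\eqref{rec1}. It follows that $j=0$ and $\lambda=\lambda'$, so that $\DD=\DD'$.

By Lemma~\ref{lem:recover}\eqref{rec2}, the varieties $\Xb$ and $\overline{X'}$ have the same prime divisors. They are smooth and affine, so $\kb[X]=\kb[X']$. Taking Galois invariants gives $k[X]=k[X']$, which means that $\psi$ is an isomorphism.
\end{proof}

\section{Construction of the torsors of Theorem~\ref{thm:main}}\label{sec:examples}

For an odd prime $p$, we denote by $\zeta$ a primitive $p$-th root of unity and write $R=\ZZ[\zeta]$ and $F=\QQ(\zeta)$. Let $\mathfrak d$ be the different of $F$; it divides $pR$. Each fractional ideal $I$ is a lattice for the group $C_p=\langle\zeta\rangle$. The pairing $(x,y)\mapsto\Tr_{F/\QQ}(xy)$ identifies its dual with $I^\vee=I^{-1}\mathfrak d^{-1}$.

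\subsection{Ideals with large $\beta$}

\begin{prop}\label{prop:ideal}
Let $B\ge1$ be an integer. For every sufficiently large prime $p$, there is a non-zero ideal $I\subset R$ with $\beta(I)>B$.
\end{prop}

\begin{proof}
Assume $p\ge B$. We bound the number of ideal classes which contain an ideal $I$ with $\beta(I)\le B$. For such an ideal there are non-zero $x\in I$ and $y\in I^\vee$ such that the integers $t_i=\Tr(\zeta^ixy)$ satisfy
\[
\sum_{i=0}^{p-1}|t_i|\le Bp .
\]
The number of vectors in $\ZZ^p$ with this property is at most $2^p\binom{Bp+p}{p}\le2^{(B+2)p}$.

Put $z=pxy\ne0$. By Fourier inversion, $z=\sum_it_i\zeta^{-i}$. So $z$ is determined by the $t_i$, and its complex conjugates have absolute value at most $Bp\le p^2$. The ideal $zR$ thus has norm at most $p^{2p}$. Every non-zero prime ideal of $R$ has norm at least $p$, since its residue field has characteristic $p$ or contains a primitive $p$-th root of unity. Therefore $zR$ has at most $2p$ prime factors, counted with multiplicity, and at most $2^{2p}$ divisors.

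The factorisation
\[
zR=(xI^{-1})\cdot(yI\mathfrak d)\cdot(p\mathfrak d^{-1})
\]
into integral ideals shows that the class of $I^{-1}$ is represented by one of these divisors. Hence at most $2^{(B+4)p}$ ideal classes have $\beta\le B$. On the other hand, the class number of $F$ is at least the relative class number $h_p^-$, and $\log h_p^-\sim\frac14\,p\log p$ as $p\to\infty$ \cite[Theorem 4.20]{Was97}. For large $p$, some class therefore has $\beta>B$.
\end{proof}

\subsection{The torus}
From now on, $k$ and $n\ge3$ are as in Theorem~\ref{thm:main}. By Dirichlet's theorem and Proposition~\ref{prop:ideal}, we can choose a prime $p$ and a non-zero ideal $I\subset R$ such that
\begin{equation}\label{eq:choice}
p>n,\qquad p\equiv-1\pmod{2\varphi(n)},\qquad \beta(I)>8\cdot n!\,.
\end{equation}
We put
\[
G=S_n\times C_p,\qquad M=A_{n-1}\otimes I,\qquad N=(\ZZ^n/\ZZ)\otimes I^\vee,
\]
where $\ZZ\subset\ZZ^n$ is the diagonal. If $k$ is a number field, we write $k_0=k$. In both cases $k_0$ is Hilbertian, so it has a Galois extension $L$ with group $G$ \cite[Chapter 16]{FJ08}. Then $Lk/k$ also has group $G$. We let $T$ be the $k$-torus split by $Lk$ whose character lattice is $M$. Its dimension is $(n-1)(p-1)$.

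\begin{lem}\label{lem:torus}
We have $\beta(T)>8$ and $\End_k(T)=R$.
\end{lem}

\begin{proof}
Write a non-zero $m\in M$ as $(x_1,\dots,x_n)\in I^n$ with $\sum x_i=0$, and represent a non-zero $v\in N$ by $(y_1,\dots,y_n)\in(I^\vee)^n$. Then $\langle m,v\rangle=\sum\Tr(x_iy_i)$. The $x_i$ are not all equal, and neither are the $y_i$. Permuting the $x_i$, or the $y_i$, does not change $\|m\|_v$, so we may assume that $x_1\ne x_2$ and $y_1\ne y_2$. For the transposition $\tau=(1\,2)$ we have
\[
\langle\zeta^im,v\rangle-\langle\zeta^i\tau m,v\rangle=\Tr\bigl(\zeta^i(x_1-x_2)(y_1-y_2)\bigr).
\]
Summing absolute values over $0\le i<p$ gives $|G|\cdot\|m\|_v\ge p\,\beta(I)$. Hence $\beta(T)\ge\beta(I)/n!>8$.

The representation $A_{n-1}\otimes\QQ$ of $S_n$ is absolutely irreducible. So the $G$-endomorphisms of $M\otimes\QQ$ are the $C_p$-endomorphisms of $F$, that is, the multiplications by elements of $F$. Those which preserve $M$ are those which preserve $I$, and they form the ring $R$.
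\end{proof}

In particular, $H^1(k,T)$ is an $R$-module. Theorem~\ref{thm:rigid} and Lemma~\ref{lem:iso} now give the birational classification of all $T$-torsors.

\begin{cor}\label{cor:classification}
Two $T$-torsors $X$ and $X'$ are birational if and only if $[X']=u[X]$ for some $u\in R^\times$.\qed
\end{cor}

For the stable classification we need the next lemma. The torus $T_1$ in its proof is even rational, by a theorem of Klyachko \cite{Kly88}, but its stable rationality is elementary and suffices here.

\begin{lem}\label{lem:factor}
There is a $k$-torus $T'$ such that $T\times T'$ is stably rational.
\end{lem}

\begin{proof}
Let $T'$ and $T_1$ be the tori with character lattices $A_{n-1}\otimes I^{-1}$ and $A_{n-1}\otimes R$. By Steinitz's theorem $I\oplus I^{-1}\simeq R^2$, so $T\times T'\simeq T_1\times T_1$.

As a $C_p$-lattice, $R$ is isomorphic to $A_{p-1}\subset\ZZ[C_p]=\ZZ^p$. Consider the exact sequence of $G$-lattices
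\[
0\to A_{n-1}\otimes A_{p-1}\to\ZZ^n\otimes\ZZ^p\to\ZZ^n\oplus\ZZ^p\to\ZZ\to0 ,
\]
where the middle map sends a matrix to its row sums and column sums, and the next one is $(a,b)\mapsto\sum a_i-\sum b_j$. The latter has a $G$-equivariant section, since $n$ and $p$ are coprime. We deduce an exact sequence
\[
0\to A_{n-1}\otimes A_{p-1}\to(\ZZ^n\otimes\ZZ^p)\oplus\ZZ\to\ZZ^n\oplus\ZZ^p\to0 .
\]
Thus $T_1=Q_1/Q_2$, where $Q_1$ and $Q_2$ are quasi-trivial tori, hence rational. By Hilbert's Theorem 90, $Q_1$ is birational to $T_1\times Q_2$. So $T_1$ is stably rational.
\end{proof}

\subsection{The torsor}

\begin{lem}\label{lem:class}
There is a $T$-torsor $X$ such that the annihilator of $[X]$ in $R$ is $nR$. If $k$ is a number field, $X$ can be chosen so that the varieties $X^{(r)}$, with $r$ prime to $n$, are isomorphic over every completion of $k$.
\end{lem}

\begin{proof}
Let $C\subset S_n\subset G$ be generated by an $n$-cycle. It acts trivially on $I^\vee$, and $\ZZ^n\simeq\ZZ[C]$. For odd $i$, the Tate cohomology of $N$ is therefore
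\begin{equation}\label{eq:tate}
\widehat H^i(C,N)\simeq\widehat H^{i+1}(C,\ZZ)\otimes I^\vee\simeq I^\vee/nI^\vee .
\end{equation}
These isomorphisms commute with all endomorphisms of the abelian group $I^\vee$. As an $R$-module, $I^\vee/nI^\vee$ is isomorphic to $R/nR$. We fix a generator $\xi_0$ of it.

Suppose first that $k=k_0(t)$, so that $H^1(k,T)=H^1(G,N\otimes L(t)^\times)$. Let $\theta$ be a primitive element of $L^C$ over $k_0$. The conjugates of $t-\theta$ generate a submodule $\ZZ[G/C]\subset L(t)^\times$. It is a direct summand, a retraction being given by the corresponding valuations. By Shapiro's lemma, $H^1(C,N)$ is a direct summand of the $R$-module $H^1(k,T)$, and we take $[X]=\xi_0$.

Suppose now that $k$ is a number field, and let $\mathcal C_L$ be the id\`ele class group of $L$. We use the Tate--Nakayama isomorphisms \cite[\S6.3]{PR94}
\[
\widehat H^i(G,N\otimes \mathcal C_L)\simeq\widehat H^{i-2}(G,N),\qquad H^1(k_\nu,T)\simeq\widehat H^{-1}(G_\nu,N),
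\]
where $G_\nu$ is a decomposition group at the place $\nu$. Both are functorial in $N$. The central subgroup $C_p\subset G$ acts trivially on $\widehat H^*(G,N)$. So these groups are killed by $1-\zeta$, and hence by $p$. By the cohomology sequence associated with $L^\times$, the id\`eles and $\mathcal C_L$, the kernel and the cokernel of the $R$-linear map
\[
H^1(k,T)\to\bigoplus_\nu H^1(k_\nu,T)
\]
are killed by $p$. Both sides are torsion groups, so this map is an isomorphism on their prime-to-$p$ parts.

By Chebotarev's theorem, there is a finite place $\nu_0$ with $G_{\nu_0}=C$. By \eqref{eq:tate}, we have $H^1(k_{\nu_0},T)\simeq I^\vee/nI^\vee$. Let $[X]$ be the class of order prime to $p$ whose localisation is $\xi_0$ at $\nu_0$ and zero elsewhere. Its annihilator is $nR$.

For $\nu\ne\nu_0$, all the $X^{(r)}$ become isomorphic to $T$ over $k_\nu$. Over $k_{\nu_0}$, the group $\GL(I^\vee)\simeq\GL_{p-1}(\ZZ)$ acts on $T$ by group automorphisms, because $C$ acts trivially on $I^\vee$. As $p-1\ge2$, this group is transitive on the elements of order $n$ of $I^\vee/nI^\vee$. These include the $r\xi_0$ with $r$ prime to $n$, and we conclude by Lemma~\ref{lem:iso}.
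\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The last ingredient is the following consequence of our choice of $p$.

\begin{lem}\label{lem:units}
Let $u\in R^\times$ and $t\in\ZZ$ be such that $u\equiv t\pmod{nR}$. Then $t\equiv\pm1\pmod n$.
\end{lem}

\begin{proof}
We can write $u=\zeta^iu_0$, with $u_0$ a real unit \cite[Proposition 1.5]{Was97}. Since $u\equiv t\equiv\overline u$, we have $1-\zeta^{2i}\in nR$. If this element were non-zero, it would divide $p$, and then $n$ would divide $p$. As $1<n<p$, we get $\zeta^i=1$, so $u$ is real.

Taking the norm from the maximal real subfield of $F$ to $\QQ$ gives
\[
t^{(p-1)/2}\equiv\pm1\pmod n .
\]
In particular, $t$ is prime to $n$. By \eqref{eq:choice} we have $(p-1)/2\equiv-1\pmod{\varphi(n)}$, so the left-hand side is the inverse of $t$ modulo $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the torsor of Lemma~\ref{lem:class}. It has order $n$, since $nR\cap\ZZ=n\ZZ$, and it satisfies \eqref{main3}. Let $r,s$ be prime to $n$.

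By Corollary~\ref{cor:classification}, $X^{(r)}$ and $X^{(s)}$ are birational if and only if $ur\equiv s\pmod{nR}$ for some $u\in R^\times$. By Lemma~\ref{lem:units}, this happens exactly when $r\equiv\pm s\pmod n$. This proves \eqref{main1}.

A torsor becomes trivial when pulled back to itself, and hence so do its multiples. Each of the classes $r[X]$ and $s[X]$ is a multiple of the other, so
\[
X^{(r)}\times T\simeq X^{(r)}\times X^{(s)}\simeq X^{(s)}\times T .
\]
We multiply by the torus $T'$ of Lemma~\ref{lem:factor}. As $T\times T'$ is stably rational, we obtain \eqref{main2}.
\end{proof}

\end{document}
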